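\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathsf T}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{\Lambda}
\newcommand{\Ups}{\Upsilon}
\newcommand{\les}{\lesssim}
\newcommand{\muu}{\vec\mu}
\newcommand{\rhoo}{\vec\rho}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

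\title{Relaxation of the free field under the hyperbolic $\Phi^3_3$-dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the hyperbolic $\Phi^3_3$-model, the quadratic stochastic damped wave equation on $\T^3$ with space-time white noise, in the weakly nonlinear regime. Oh, Okamoto, and Tolomeo solved this equation globally for data drawn from the Gibbs measure and locally for data drawn from the Gaussian free field, and showed that these two measures are mutually singular.

We prove that the solution starting from almost every free field datum is global and converges in law to the Gibbs measure at an exponential rate. The main new observation is that averaging in time removes the singularity: the time-averaged law is absolutely continuous with respect to the Gibbs measure. We also prove a logarithmic Sobolev inequality for the $\Phi^3_3$-measure and deduce that the invariant Gibbs dynamics is exponentially mixing. This settles the ergodicity problem left open in their work.
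\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

This paper concerns the hyperbolic $\Phi^3_3$-model on $\T^3=(\R/2\pi\mathbb Z)^3$:
\begin{equation}\label{NLW}
\partial_t^2u+\partial_tu+(1-\Delta)u-\s\wick{u^2}+6A|W(u)|W(u)\,u=\sqrt2\,\xi,
\qquad W(u)=\int_{\T^3}\wick{u^2}\,dx,
\end{equation}
where $\xi$ is a space-time white noise. Let $\mu$ be the massive Gaussian free field, $\mu_0$ the white noise measure, and $\muu=\mu\otimes\mu_0$. The Gibbs measure of \eqref{NLW} is $\rhoo=\rho\otimes\mu_0$, where $\rho$ is the $\Phi^3_3$-measure
\[
d\rho=Z^{-1}\exp\Big(\frac\s3\int_{\T^3}\wick{u^3}\,dx-A|W(u)|^3\Big)d\mu .
\]

Stochastic quantization \cite{PW,RSS} proposes to obtain $\rho$ by starting the equation from a state that one can sample, such as the free field, and letting time run. Oh, Okamoto, and Tolomeo \cite{OOT} constructed $\rho$ for small $|\s|$ and showed that it is not normalizable for large $|\s|$. Building on \cite{GKO}, they solved \eqref{NLW} locally in time for data with law $\muu$. They solved it globally for data with law $\rhoo$, and proved that $\rhoo$ is invariant.

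Two steps of the program remained. First, $\rho$ and $\mu$ are mutually singular, so invariance of $\rhoo$ gives no direct information on solutions starting from the free field. The nonlinearity is not defocusing, and no energy estimate is available to rule out blowup. Second, ergodicity of $\rhoo$ was left open; see \cite[Remark 1.7]{OOT}. We carry out both steps. Precise statements are in Theorems \ref{T:LSI}, \ref{T:mix}, and \ref{T:free}.

\begin{theorem}\label{T:0}
Let $|\s|$ be small and $A$ large.
\begin{itemize}
\item[(i)] For $\muu$-almost every initial datum, the solution to \eqref{NLW} is almost surely global, and it converges in law to $\rhoo$ at an exponential rate.
\item[(ii)] The invariant Gibbs dynamics is exponentially mixing in $L^2(\rhoo)$.
\end{itemize}
\end{theorem}

Let us review related work. For wave equations with space-time white noise, Tolomeo proved unique ergodicity in the non-singular setting \cite{To1}. He then proved ergodicity and conditional uniqueness, without a rate, for the two-dimensional $P(\Phi)_2$-model \cite{To2}. Recently, Barashkov, Di Ges\`u, and Laarne \cite{BDL} obtained exponential $L^2$ convergence for the two-dimensional $\Phi^4$ and sine-Gordon models. Their work is the closest to Theorem \ref{T:0}\,(ii). In these two-dimensional models the Gibbs measure is equivalent to the free field. The two-dimensional cubic equation is also globally well-posed by pathwise estimates \cite{GKOT}.

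In three dimensions, the global results for singular Gibbs measures in \cite{Br,OOT,BDNY} concern Gibbs-distributed data. For those models we know of no earlier global result for free field data, and of no earlier ergodicity result.

\subsection{The $\Phi^3_3$-measure}

We use the normalized measure on $\T^3$ and put $\Ld=1-\Delta$. Let $\pi_N$ be the projection onto the frequencies $|n|_\infty\le N$, and write $u_N=\pi_Nu$. Let $E_N$ be the space of real functions with these frequencies, equipped with the $L^2$ inner product $\jb{\cdot,\cdot}$. The symbol $\nabla$ always denotes the gradient on $E_N$. With $c_N=\sum_{|n|_\infty\le N}\jb n^{-2}$, set
\[
W_N(u)=\int(u_N^2-c_N)\,dx,\qquad P_N(u)=\frac13\int(u_N^3-3c_Nu_N)\,dx,\qquad \phi(w)=A|w|^3 .
\]
Let $\mu_N=(\pi_N)_\#\mu$, and define on $E_N$
\[
V=-\s P_N+\phi(W_N),\qquad U=\tfrac12\|u\|_{H^1}^2+V,\qquad d\rho_N=Z_N^{-1}e^{-V}d\mu_N .
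\]
Thus
\begin{equation}\label{gradV}
\nabla V(u)=-\s\pi_N\wick{u^2}+2\phi'(W_N(u))\,u .
\end{equation}
We write $\muu_N$ and $\rhoo_N$ for the products of $\mu_N$ and $\rho_N$ with the standard Gaussian measure on $E_N$. The truncated measure of \cite{OOT} is the product of $\rho_N$ with the Gaussian law of the remaining modes, so $\rho_N\to\rho$ weakly by \cite[Theorem 1.8]{OOT}.

Throughout, $0<|\s|\le\s_*$ for a small absolute constant $\s_*$, and $A\ge1$ is large enough for \cite[Theorems 1.8 and 1.15]{OOT} to hold. Put
\[
\mathcal E(F)=\int\|\nabla F\|_{H^{-1}}^2\,d\rho_N .
\]

\begin{theorem}[logarithmic Sobolev inequality]\label{T:LSI}
There is $C$, independent of $N$, such that for all $F\in C^1_b(E_N)$ with $\int F^2d\rho_N=1$,
\[
\int F^2\log F^2\,d\rho_N\le C\,\mathcal E(F).
\]
Consequently, the same inequality holds for $\rho$ and $C^1_b$ cylinder functions.
\end{theorem}

This is the inequality in the Cameron--Martin metric, which implies the one with $\|\nabla F\|_{L^2}$. For one-dimensional focusing measures, such inequalities were studied in \cite{CFL,LLT}. The proof for $\Phi^4_3$ in \cite{BD} uses correlation inequalities, which are not available here. We use the F\"ollmer drift together with the change of variables of Barashkov and Gubinelli \cite{BG}.

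\subsection{Hyperbolic $\Phi^3_3$-model}

Let $\HH^s=H^s\times H^{s-1}$ and fix a small $\eps_0>0$. For $x\in\HH^{-\frac12-\eps_0}$, let $X^N(t)=X^N(t;x)=(u^N,\partial_tu^N)(t)$ solve the truncated equation of \cite{OOT}:
\begin{equation}\label{NLWN}
(\partial_t^2+\partial_t+\Ld)u^N+\nabla V(\pi_Nu^N)=\sqrt2\,\xi,\qquad X^N(0)=x .
\end{equation}
Let $\Sigma$ be the set of $x$ for which $X^N$ converges almost surely in $C(\R_+;\HH^{-\frac12-\eps_0})$. For $x\in\Sigma$, call the limit $X(t;x)$ and put $\TT_tG(x)=\E\,G(X(t;x))$.

By \cite[Theorem 1.15]{OOT} and its proof, $\rhoo(\Sigma)=1$ and $\rhoo$ is invariant. Moreover, the stationary solution to \eqref{NLWN} converges in law, as a process, to $X(\cdot\,;x)$ with $x\sim\rhoo$.

\begin{theorem}[exponential mixing]\label{T:mix}
There are $C,c>0$ such that for all $G\in L^2(\rhoo)$ and $t\ge0$,
\[
\|\TT_tG-\rhoo(G)\|_{L^2(\rhoo)}\le Ce^{-ct}\|G\|_{L^2(\rhoo)} .
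\]
\end{theorem}

Let $\muu_A$ be the probability measure proportional to $e^{-\phi(W(u))}\muu$. It has the same null sets as $\muu$. The next theorem is our main result.

\begin{theorem}[free field data]\label{T:free}
There are $C,c>0$ such that the following hold.
\begin{itemize}
\item[(i)] $\muu(\Sigma)=1$. More generally, for each $h\in\HH^1$ we have $x+h\in\Sigma$ for $\muu$-almost every $x$.
\item[(ii)] For $x\sim\muu_A$, the measure $\bar\nu_t=\int_t^{t+1}\Law(X(s;x))\,ds$ is absolutely continuous with respect to $\rhoo$ for every $t\ge0$, and
\[
\Big\|\frac{d\bar\nu_t}{d\rhoo}-1\Big\|_{L^2(\rhoo)}\le Ce^{-ct}.
\]
For any initial law absolutely continuous with respect to $\muu$, we have $\bar\nu_t\ll\rhoo$ and $\bar\nu_t\to\rhoo$ in total variation.
\item[(iii)] Let $G$ be bounded and Lipschitz on $\HH^{-2}$, and let $\varpi$ be $\muu_A$ or $\rhoo$. Then
\[
\int\sup_{s\ge t}|\TT_sG(x)-\rhoo(G)|\,d\varpi(x)\le Ce^{-ct}\big(\|G\|_\infty+\Lip G\big).
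\]
In particular, $|\TT_tG(x)-\rhoo(G)|\le C(x,G)e^{-ct/2}$ for $(\muu+\rhoo)$-almost every $x$.
\end{itemize}
\end{theorem}

Here is a heuristic for (ii), which is not used in the proof. The density of the tamed free field with respect to $\rho_N$ is proportional to $e^{-\s P_N}$. The variance of $P_N$ grows like $\log N$, which causes the singularity. Along the linear wave flow, however, the covariance of $P_N$ at times $s$ and $t$ behaves like $\log\frac1{|t-s|}$. The time average of $e^{-\s P_N}$ should therefore behave like a one-dimensional multiplicative chaos \cite{Ka}, which is bounded in $L^2$ for small $|\s|$.

The proof has three steps.
\begin{itemize}
\item[\bf 1.] In Section \ref{S:LSI} we bound entropy by Fisher information and prove Theorem \ref{T:LSI}. In Section \ref{S:mix} we deduce Theorem \ref{T:mix}.
\item[\bf 2.] In Section \ref{S:avg} we split the density into dyadic increments. The increment at frequency $L$ decorrelates within time $L^{-9/10}$, and over that time it can be compared with its linear evolution. This bounds the time-averaged density uniformly in $N$.
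\item[\bf 3.] In Section \ref{S:GWP} we use this bound in place of invariance in the globalization argument of \cite{OOT}.
\end{itemize}

\begin{remark}
The passage from a logarithmic Sobolev inequality and a tail bound on the Hessian to dimension-free hypocoercivity is the criterion of \cite{BDL}, which builds on \cite{CLW}. We include a short proof of the version we need, following \cite{DMS}. The idea of globalizing solutions through $L^p$ bounds on a transported density is due to Forlano and Tolomeo \cite{FT}. They work with densities at a fixed time, whereas here there is no density at time zero.
\end{remark}

\begin{remark}
By (iii), $\rhoo$ is the only invariant probability measure that is absolutely continuous with respect to $\muu+\rhoo$. We do not claim uniqueness among all invariant measures. Our $\s_*$ may be smaller than the constant in \cite{OOT}. Part (i) allows shifts in $\HH^1$, while the local theory allows $\HH^s$ for $s>\frac12$.
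\end{remark}

\section{Notations and basic lemmas}

We write $C_0$ for absolute constants. Constants denoted by $C$ or $c$, or implicit in $\les$, may depend on $\s$, $A$, and auxiliary exponents, but never on a frequency cutoff. Relative entropy is denoted by $\Ent(\cdot|\cdot)$. Until Section \ref{S:GWP}, $N$ is fixed, $W=W_N$, and $1\le M\le N$.

\subsection{Sobolev and Besov spaces}

Let $\C^s=B^s_{\infty,\infty}$, so that $H^{s+3/2}\subset\C^s$. Duality and the fractional Leibniz rule \cite[Lemma 2.1]{OOT} give
\begin{equation}\label{tri}
\Big|\int fgh\,dx\Big|\le C_0\|f\|_{\C^{-2/3}}\big(\|g\|_{L^2}\|h\|_{H^{3/4}}+\|g\|_{H^{3/4}}\|h\|_{L^2}\big).
\end{equation}
In particular, $\|fg\|_{H^{-3/4}}\le C_0\|f\|_{\C^{-2/3}}\|g\|_{H^{3/4}}$. We also use the Strichartz estimate for the Klein--Gordon equation (see \cite[Section 5.2]{OOT}):
\begin{equation}\label{Str}
\|\cos(t\sqrt\Ld)f\|_{L^4([0,1]\times\T^3)}\les\|f\|_{H^{1/2}} .
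\end{equation}

\subsection{Tools from stochastic analysis}

Let $Y(t)$, $0\le t\le1$, be the Brownian motion in $E_N$ with $Y(1)\sim\mu_N$, and let $\E_t$ denote conditional expectation in its filtration. When the time variable is omitted it equals $1$. Wick powers of $Y(t)$ are taken with variance $tc_N$, so they are martingales. Define
\[
\ZZ(t)=\int_0^t\Ld^{-1}\pi_N\wick{Y(t')^2}\,dt',\qquad
\alpha_N=\frac{\s^2}2\E\int_0^1\|\dot\ZZ\|_{H^1}^2\,dt .
\]

The symbol $\B$ denotes a nonnegative random variable, changing from line to line, that depends only on $Y(\cdot)$ and has all moments bounded uniformly in the cutoffs. Standard Wiener chaos estimates \cite[Lemma 3.2]{OOT} give, for $\eps>0$,
\begin{equation}\label{gauss}
\|Y_M\|_{\C^{-\frac12-\eps}}+\|\wick{Y_M^2}\|_{\C^{-1-\eps}}
+\int_0^1\big(\|Y(t)\|_{\C^{-2/3}}^2+\|\dot\ZZ(t)\|_{H^{1-\eps}}\big)dt\le\B .
\end{equation}
The $n$th Fourier coefficient of $\wick{Y_M(t)^2}$ has variance at most $C_0\jb n^{-1}$. Hence
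\begin{equation}\label{log}
\E\|\pi_M\wick{Y_M^2}\|_{H^{-1}}^2+\E\|\pi_M\ZZ\|_{H^1}^2\le C_0\log 2M .
\end{equation}

\begin{lemma}[F\"ollmer \cite{Fo}; see also \cite{Le}]\label{L:Fo}
Let $\nu=\varphi\mu_N$ be a probability measure with $\varphi$ bounded. There is an adapted, absolutely continuous process $\Theta$ with $\Theta(0)=0$ such that
\[
u:=Y+\Theta\sim\nu,\qquad \Ent(\nu|\mu_N)=\frac12\E\int_0^1\|\dot\Theta\|_{H^1}^2\,dt .
\]
If $\varphi$ is positive and $C^1_b$, then $\dot\Theta(t)=\Ld^{-1}\E_t[\nabla\log\varphi(u)]$.
\end{lemma}

Here $Y(t)+\Theta(t)$ is the $h$-transform of $Y$ with $h(t,y)=\E\,\varphi(y+Y(1)-Y(t))$. Its drift is smooth for $t<1$. By the Yamada--Watanabe theorem it is a strong solution, so several measures can be represented with the same $Y$.

Girsanov's theorem, applied to stopped drifts, gives the following for any adapted $\Theta$ of almost surely finite energy and any $G\ge0$:
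\begin{equation}\label{Gir}
\E\Big[G(Y+\Theta)\exp\Big(-\int_0^1\jb{\dot\Theta,dY}_{H^1}-\frac12\int_0^1\|\dot\Theta\|_{H^1}^2dt\Big)\Big]\le\int G\,d\mu_N .
\end{equation}

\begin{lemma}[{\cite[Lemma 3.6 and Section 3.2]{OOT}}]\label{L:OOT}
We have $|\log Z_N-\alpha_N|\le C$. Moreover, for all $f\in E_N$,
\[
\|f\|_{L^2}^6\le C_0\big|2\jb{Y,f}+\|f\|_{L^2}^2\big|^3+C_0\|f\|_{H^1}^2+\B .
\]
\end{lemma}

\section{Logarithmic Sobolev inequality}\label{S:LSI}

\subsection{Entropy and moment bounds}

For $\nu$, $\Theta$, and $u$ as in Lemma \ref{L:Fo}, put
\[
\Ups=\Theta-\s\ZZ,\qquad e=\int_0^1\|\dot\Ups\|_{H^1}^2dt,\qquad \Gamma=e+|W(u)|^3 .
\]
The density $e^{-V}$ is bounded for fixed $N$, so this applies to $\rho_N$ and its bounded tilts.

\begin{lemma}\label{L:ent}
For $0\le s\le\frac56$,
\begin{gather}
\|\Theta\|_{H^s}\le C_0(\Gamma+\B)^{\frac{1+2s}6},\label{e1}\\
\Big|\int Y_M\Theta_M^2\Big|+\Big|\int\Theta_M^3\Big|+\|Y\Theta\|_{H^{-1}}^2+\|\Theta^2\|_{H^{-1}}^2+\|u\|_{\C^{-2/3}}^2\le C_0\Gamma+\B,\label{e2}\\
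\tfrac14\E\Gamma-C\le\Ent(\nu|\rho_N)\le C(1+\E\Gamma).\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{gauss}, $W(u)$ differs from $2\jb{Y,\Ups}+\|\Ups\|_{L^2}^2$ by at most $\B(1+\|\Ups\|_{L^2})$. Since $\|\Ups\|_{H^1}^2\le e$, Lemma \ref{L:OOT} gives $\|\Ups\|_{L^2}^6\le C_0\Gamma+\B$. Interpolation yields \eqref{e1}.

By \eqref{tri} and Sobolev's inequality, the five terms in \eqref{e2} are bounded by
\[
\B\|\Theta\|_{L^2}\|\Theta\|_{H^{3/4}},\quad C_0\|\Theta\|_{H^{1/2}}^3,\quad \B\|\Theta\|_{H^{3/4}}^2,\quad C_0\|\Theta\|_{H^{1/4}}^4,\quad \B+C_0\|\Theta\|_{H^{5/6}}^2 .
\]
The resulting powers of $\Gamma+\B$ are $\frac7{12},1,\frac56,1,\frac89$. Young's inequality gives \eqref{e2}.

Finally, expand
\begin{equation}\label{Pexp}
P_M(u)=P_M(Y)+\int\wick{Y_M^2}\,\Theta_M+\int Y_M\Theta_M^2+\frac13\int\Theta_M^3 .
\end{equation}
For $M=N$, the first term has mean zero and the second has mean $\E\int_0^1\jb{\dot\ZZ,\dot\Theta}_{H^1}dt$. Completing the square gives
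\[
\Ent(\nu|\rho_N)=\E\Big[\frac e2+\phi(W(u))-\s\int Y\Theta^2-\frac\s3\int\Theta^3\Big]+\log Z_N-\alpha_N .
\]
Then \eqref{e3} follows from \eqref{e2} and Lemma \ref{L:OOT}, since $A\ge1$ and $|\s|$ is small.
\end{proof}

\begin{lemma}\label{L:mom}
\textup{(i)} For $\nu=\rho_N$, any finite $p$, and any $\eps>0$, we have $\E\|\Theta\|_{H^{1-\eps}}^p\le C$.

\textup{(ii)} For $|k|\le8$, we have $\int e^{k\s P_M}d\rho_N\le CM^{C_0\s^2}$.
\end{lemma}

\begin{proof}
(i) Let $G=\|\nabla V\|_{H^{-1-\eps}}$. For any $\nu$ as above, \eqref{gradV}, \eqref{e1}, and \eqref{e2} give $G(u)\le C\Gamma+\B$. Hence $\int G\,d\nu\le C(1+\Ent(\nu|\rho_N))$. Taking $\nu=\rho_N(\,\cdot\,|G>\lambda)$ shows that $G$ has an exponential tail under $\rho_N$. For $\nu=\rho_N$ we have $\dot\Theta(t)=-\Ld^{-1}\E_t\nabla V(u)$, and (i) follows from Jensen's inequality.

(ii) Take $\nu$ proportional to $e^{k\s P_M}\rho_N$. By \eqref{Pexp}, \eqref{log}, and \eqref{e2},
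\[
|\E P_M(u)|\le C_0\sqrt{\log2M}\,(\E\Gamma)^{1/2}+C_0|\s|\log2M+C_0\E\Gamma+C .
\]
For small $|\s|$, \eqref{e3} therefore gives
\[
\log\int e^{k\s P_M}d\rho_N=k\s\,\E P_M(u)-\Ent(\nu|\rho_N)\le C_0\s^2\log2M+C.\qedhere
\]
\end{proof}

\subsection{A bound by the Fisher information}

\begin{proposition}\label{P:def}
If $F\in C^1_b(E_N)$ and $\nu=F^2\rho_N$ is a probability measure, then
\[
\Ent(\nu|\rho_N)+\int\big(\|u\|_{\C^{-2/3}}^2+|W|^3\big)d\nu\le C(1+\mathcal E(F)).
\]
\end{proposition}

\begin{proof}
By approximation we may assume that $\inf F>0$. By Lemma \ref{L:ent}, it suffices to show that $\E\Gamma\le C(1+\mathcal E(F))$. We abbreviate $\phi'=\phi'(W(u))$ and $\phi''=\phi''(W(u))$.

By Lemma \ref{L:Fo} and \eqref{gradV}, $\dot\Ups$ is a martingale, and its terminal value satisfies
\begin{equation}\label{EL}
\dot\Ups(1)+2\phi'\Ld^{-1}u=\Ld^{-1}R,\qquad R:=\nabla\log F^2(u)+\s\pi_N(2Y\Theta+\Theta^2).
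\end{equation}
The term $\wick{Y^2}$, which diverges in $H^{-1}$, has canceled. By \eqref{e2},
\begin{equation}\label{Rup}
\E\|R\|_{H^{-1}}^2\le8\,\mathcal E(F)+C_0\s^2\E\Gamma+C .
\end{equation}

For a lower bound, we square \eqref{EL} in $H^1$. With $\varphi=d\nu/d\mu_N$, we have $\dot\Theta(1)=\Ld^{-1}\nabla\log\varphi(u)$. Gaussian integration by parts and $\operatorname{tr}_{E_N}\Ld^{-1}=c_N$ give
\[
\E\big[\phi'\jb{u,\dot\Theta(1)}\big]=\int\jb{\phi'\Ld^{-1}u,\nabla\varphi}\,d\mu_N=\E\big[\phi'W-2\phi''\|u\|_{H^{-1}}^2\big].
\]
Since $\E\|\dot\Ups(1)\|_{H^1}^2\ge\E e$ and $\phi'W=3A|W|^3$, we obtain
\begin{equation}\label{Rlow}
\E\|R\|_{H^{-1}}^2\ge\E\Big[e+12A|W|^3+(4\phi'^2-8\phi'')\|u\|_{H^{-1}}^2-4\s\phi'\jb{\Ld^{-1}u,\wick{Y^2}}\Big].
\end{equation}

We have $8\phi''\le\phi'^2+C$. Also, \eqref{e1} gives $\|u\|_{H^{-3/4}}\le C_0(\Gamma+\B)^{1/6}$. Therefore
\[
8\phi''\|u\|_{H^{-1}}^2\le\phi'^2\|u\|_{H^{-1}}^2+\tfrac18\Gamma+\B .
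\]
By \eqref{gauss}, interpolation, and Young's inequality, the last term in \eqref{Rlow} is at most
\begin{align*}
\B|\phi'|\|u\|_{H^{-19/20}}
&\le\B\big(|\phi'|\|u\|_{H^{-1}}\big)^{\frac45}\big(|\phi'|\|u\|_{H^{-3/4}}\big)^{\frac15}\\
&\le\phi'^2\|u\|_{H^{-1}}^2+\B(\Gamma+\B)^{\frac5{18}}
\le\phi'^2\|u\|_{H^{-1}}^2+\tfrac18\Gamma+\B .
\end{align*}
Thus $\E\|R\|_{H^{-1}}^2\ge\frac34\E\Gamma-C$. Comparing with \eqref{Rup} finishes the proof when $C_0\s^2\le\frac14$.
\end{proof}

\subsection{Proof of Theorem \ref{T:LSI}}

Proposition \ref{P:def} is a logarithmic Sobolev inequality with a defect. As in \cite{Ai,RW}, a weak form of the Poincar\'e inequality is enough to remove the defect. The following lemma, proved at the end of this subsection, provides it.

\begin{lemma}\label{L:spread}
Let $\delta>0$, $F\in C^1_b(E_N)$, and $a<b$. If $\rho_N(F\le a)\ge\delta$ and $\rho_N(F\ge b)\ge\delta$, then $(b-a)^2\le C_\delta\,\mathcal E(F)$.
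\end{lemma}

Proposition \ref{P:def} extends by approximation to bounded Lipschitz functions. If such a function $h$ is nonzero only on a set of measure at most $\delta$, then the normalization of $h^2\rho_N$ has entropy at least $\log\frac1\delta$. For a small $\delta<\frac14$, independent of $N$, it follows that $\|h\|_{L^2(\rho_N)}^2\le\mathcal E(h)$.

Given $F$, let $a$ and $b$ be its quantiles of orders $\delta$ and $1-\delta$. Then
\[
|F-a|\le(b-a)+(F-b)_++(a-F)_+ .
\]
Lemma \ref{L:spread} controls the first term and the preceding bound controls the other two. Hence
\begin{equation}\label{PI}
\operatorname{Var}_{\rho_N}(F)\le C\,\mathcal E(F).
\end{equation}
By Rothaus' lemma \cite[Proposition 5.1.3]{BGL}, \eqref{PI} and Proposition \ref{P:def} imply Theorem \ref{T:LSI} for $\rho_N$. The statement for $\rho$ follows by weak convergence. \qed

\begin{proof}[Proof of Lemma \ref{L:spread}]
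Represent $\rho_N(\,\cdot\,|F\le a)$ and $\rho_N(\,\cdot\,|F\ge b)$ as $u^i=Y+\s\ZZ+\Ups^i$, $i=0,1$, with the same $Y$. Both measures have entropy at most $\log\frac1\delta$, so $\E[e^0+e^1]\le C_\delta$ by \eqref{e3}.

For $r\in[0,1]$, put $\Ups^r=(1-r)\Ups^0+r\Ups^1$, $\Theta^r=\s\ZZ+\Ups^r$, and $u^r=Y+\Theta^r$. By \eqref{Gir},
\begin{equation}\label{comp}
\E\big[\|\nabla F(u^r)\|_{H^{-1}}^2e^{-\ell_r}\big]\le\mathcal E(F),
\end{equation}
where
\[
\ell_r=V(u^r)+\log Z_N+\int_0^1\jb{\dot\Theta^r,dY}_{H^1}+\frac12\int_0^1\|\dot\Theta^r\|_{H^1}^2dt .
\]

It\^o's formula gives $P_N(Y)=\int_0^1\jb{\dot\ZZ,dY}_{H^1}$ and
\[
\int\wick{Y^2}\,\Theta^r=\int_0^1\jb{\dot\ZZ,\dot\Theta^r}_{H^1}dt+2\int_0^1\jb{Y(t)\Theta^r(t),dY(t)} .
\]
Inserting these into \eqref{Pexp}, we find that the divergent terms cancel pathwise:
\begin{align*}
\ell_r={}&\phi(W(u^r))-\s\int Y(\Theta^r)^2-\frac\s3\int(\Theta^r)^3+\frac12\int_0^1\|\dot\Ups^r\|_{H^1}^2dt\\
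&+\int_0^1\jb{\dot\Ups^r,dY}_{H^1}-2\s\int_0^1\jb{Y(t)\Theta^r(t),dY(t)}\\
&+(\log Z_N-\alpha_N)+\Big(\alpha_N-\frac{\s^2}2\int_0^1\|\dot\ZZ\|_{H^1}^2dt\Big).
\end{align*}

The first line is at most $\B(1+e^0+e^1)^3$ for all $r$. The second line is affine in $r$. At $r=0,1$, its two martingales have quadratic variation at most $\B(1+e^r)$, by \eqref{tri} and \eqref{gauss}. So the second line is bounded in $L^1(\Omega)$, uniformly in $r$ inside the expectation.

In the third line, the first term is bounded by Lemma \ref{L:OOT}. The second term has mean zero. The gradient of $\|\dot\ZZ(t)\|_{H^1}^2$ with respect to $Y(t)$ is $4\pi_N(Y(t)\dot\ZZ(t))$, which has bounded moments in $H^{-1}$ by \eqref{tri}. By the Gaussian Poincar\'e inequality, the second term has bounded variance.

Hence there is $K=K(\delta)$ such that, with probability at least $\frac12$, we have $\sup_r\ell_r\le K$ and $\|\Ups^1-\Ups^0\|_{H^1}\le K$. On this event,
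\[
(b-a)^2\le|F(u^1)-F(u^0)|^2\le K^2e^K\int_0^1\|\nabla F(u^r)\|_{H^{-1}}^2e^{-\ell_r}dr .
\]
Take expectations and use \eqref{comp}.
\end{proof}

\section{Exponential mixing}\label{S:mix}

The low-frequency part $(u,v)=\pi_NX^N$ of \eqref{NLWN} solves
\begin{equation}\label{SDE}
du=v\,dt,\qquad dv=-(\nabla U(u)+v)\,dt+\sqrt2\,d\beta,
\end{equation}
where $\beta$ is a standard Brownian motion in $E_N$. Since $U$ is $C^2$ and coercive, solutions are global and $\rhoo_N$ is invariant. Let $\TT^N_t$ be the transition semigroup. Its generator is $\mathcal L=\mathcal A+\mathcal S$, where
\[
\mathcal A=\jb{v,\nabla_u}-\jb{\nabla U,\nabla_v},\qquad \mathcal S=\Delta_v-\jb{v,\nabla_v}.
\]
Let $\nabla^*$ be the adjoint of $\nabla$ in $L^2(\rho_N)$, and put $\mathcal G=-\nabla^*\nabla$. For locally Lipschitz potentials bounded from below, $C^\infty_c$ is a core for both $\mathcal L$ and $\mathcal G$; see \cite{CG,GS}. In this section, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\rhoo_N)$, with Euclidean or Hilbert--Schmidt norms for tensors.

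\begin{proposition}\label{P:mix}
Uniformly in $N$, we have $\|\TT^N_tG-\rhoo_N(G)\|\le Ce^{-ct}\|G\|$.
\end{proposition}

\begin{proof}
$\bullet$ {\bf Step 1: elliptic regularity.} For $h\in E_N$,
\[
\jb{h,\nabla^2U\,h}=\|h\|_{H^1}^2-2\s\int uh^2+2\phi'(W)\|h\|_{L^2}^2+4\phi''(W)\jb{u,h}^2 .
\]
By \eqref{tri} and interpolation, $|\int uh^2|\le C_0\|u\|_{\C^{-2/3}}\|h\|_{L^2}^{5/4}\|h\|_{H^1}^{3/4}$. Thus $\nabla^2U\ge-K$, where
\[
K(u)=C_0\|u\|_{\C^{-2/3}}^{8/5}+6AW(u)^2 .
\]
These powers are smaller than those in Proposition \ref{P:def}. Hence, for all $F\in C^1_b(E_N)$,
\[
\int KF^2d\rho_N\le\tfrac12\|\nabla F\|^2+C\|F\|^2 .
\]

Let $g\in C_c^\infty(E_N)$. Apply the last bound to each component of $\nabla g$. Bochner's identity then gives
\[
\|\nabla^2g\|^2=\|\mathcal Gg\|^2-(\nabla g,\nabla^2U\,\nabla g)\le\|\mathcal Gg\|^2+\tfrac12\|\nabla^2g\|^2+C\|\nabla g\|^2 .
\]
Therefore, on the domain of $\mathcal G$,
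\begin{equation}\label{H2}
\|\nabla^2g\|\le C\|(1-\mathcal G)g\| .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: a modified norm.} Let $\Pi f$ be the average of $f$ over $v$, and let $f^\perp=f-\Pi f$. Define
\[
\mathsf Mf=\jb{v,\nabla g},\qquad g=(1-\mathcal G)^{-1}\Pi f .
\]
Then $\|\mathsf Mf\|\le\|\Pi f\|$. It suffices to verify the next three inequalities on the core, with $\Pi f$ centered in the second.

The Gaussian Poincar\'e inequality in $v$ gives $(\mathcal Lf,f)\le-\|f^\perp\|^2$.

Next,
\[
(-\mathcal A+\mathcal S)\mathsf Mf=-\mathcal Gg-\nabla^2g:(v\otimes v-I)-\mathsf Mf .
\]
The last two terms have zero average over $v$. By \eqref{H2}, their norms are at most $C\|\Pi f\|$. By \eqref{PI}, $-\mathcal G$ has a spectral gap independent of $N$. So, for $f$ of mean zero,
\[
(\mathcal Lf,\mathsf Mf)\ge c\|\Pi f\|^2-C\|f^\perp\|\|\Pi f\| .
\]

Finally, $\Pi\mathcal Lf=-\nabla^*f_1$ with $f_1=\Pi(vf)$, and $\|f_1\|\le\|f^\perp\|$. Hence
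\[
(f,\mathsf M\mathcal Lf)=-(f_1,\nabla(1-\mathcal G)^{-1}\nabla^*f_1)\ge-\|f^\perp\|^2 .
\]

For a small $\eta>0$ independent of $N$, the quantity $\frac12\|f\|^2-\eta(f,\mathsf Mf)$ is comparable to $\|f\|^2$. By the three inequalities, its derivative along $f=\TT^N_tG-\rhoo_N(G)$ is at most $-c\|f\|^2$. Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mix}]
Let $F,G$ be bounded and continuous on $\HH^{-2}$. The stationary solutions to \eqref{SDE} converge in law to the stationary process $X$. Proposition \ref{P:mix} therefore gives
\[
\big|\E[F(X(0))G(X(t))]-\rhoo(F)\rhoo(G)\big|\le Ce^{-ct}\|F\|_{L^2(\rhoo)}\|G\|_{L^2(\rhoo)} .
\]
Both marginals equal $\rhoo$, so this extends by density to all $F,G\in L^2(\rhoo)$.
\end{proof}

\section{Time averages of the free field evolution}\label{S:avg}

This section proves the key estimate.

\begin{proposition}\label{P:avg}
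Uniformly in $N$, for all $G\in L^2(\rhoo_N)$,
\[
\int\!\!\int_0^1\TT^N_t|G|\,dt\;e^{-\phi(W)}d\muu_N\le C\|G\|_{L^2(\rhoo_N)} .
\]
\end{proposition}

Fix a dyadic $L<N$, and put
\[
L'=\min(2L,N),\qquad Q=P_{L'}-P_L,\qquad \Psi=\tfrac13\Ld^{-1}\nabla Q,\qquad \tau=\lceil L^{9/10}\rceil^{-1}.
\]
Write the linear wave flow as
\[
z_t(u,v)=\mathsf c_tu+\mathsf s_tv,\qquad \mathsf c_t=\cos(t\sqrt\Ld),\qquad \mathsf s_t=\Ld^{-1/2}\sin(t\sqrt\Ld).
\]
For a random variable $R$, the notation $R=O_p(\delta)$ means $\|R\|_{L^p}\les\delta$. The notation $R=O(\delta)$ means that this holds for every finite $p$.

\subsection{Estimates on the cubic potential}

Realize $\rhoo_N$ as the law of $(Y+\Theta,v)$, with $\Theta$ from Lemma \ref{L:mom}\,(i) and $v$ an independent standard Gaussian. Call a random field \emph{admissible} if it is the sum of a field with law $\mu_N$ and a field that is $O(1)$ in $H^{1-\eps}$ for every $\eps>0$. The linear flow preserves $\muu_N$. Hence $Y+r\Theta$ and $z_t(Y+r\Theta,v)$ are admissible, uniformly in $r\in[0,1]$ and $t$.

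\begin{lemma}\label{L:adm}
At an admissible field $u$, and for any $\eps>0$,
\begin{gather}
|W|+\|u_M\|_{\C^{-2/3}}+\|\nabla P_M\|_{H^{-1-\eps}}+\|\nabla^2P_M\|_{H^{3/4}\to H^{-3/4}}=O(1),\label{a1}\\
\|\Psi\|_{H^{7/8}}+\|\nabla^2Q\|_{H^{7/8}\to H^{-7/8}}=O(L^{-1/8}).\label{a2}
\end{gather}
\end{lemma}

\begin{proof}
Write $u=Y'+\Theta'$ as in the definition. Gaussian estimates and Sobolev embedding give
\[
W=O(1),\qquad \|u_M\|_{\C^{-2/3}}=O(1),\qquad \|u_{L'}-u_L\|_{\C^{-2/3}}=O(L^{-1/8}).
\]
We have $\nabla^2P_M(g,h)=2\int u_Mg_Mh_M$ and $\|g_{L'}-g_L\|_{H^{3/4}}\le L^{-1/8}\|g\|_{H^{7/8}}$. Both Hessian bounds now follow from \eqref{tri}, by telescoping in the case of $Q$.

At $Y'$, the bound on $\nabla P_M=\pi_M\wick{u_M^2}$ is \eqref{gauss}. In every term of $\nabla Q(Y')$, the output or one of the two inputs has frequency larger than $L$. Its $n$th Fourier coefficient therefore has variance $\les(L+\jb n)^{-1}$, and $\|\nabla Q(Y')\|_{H^{-9/8}}=O(L^{-1/8})$. To pass from $Y'$ to $u$, integrate the Hessian bounds along the segment $Y'+r\Theta'$.
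\end{proof}

\begin{lemma}\label{L:conc}
Let $R$ be a polynomial on $E_N^2$. Suppose that $\|\nabla_uR\|_{H^{-7/8}}+\|\nabla_vR\|_{L^2}=O(\delta)$ at $(Y+r\Theta,v)$, uniformly in $r\in[0,1]$. Then $R=\muu_N(R)+O_4(\delta)$ under $\rhoo_N$.
\end{lemma}

\begin{proof}
The Gaussian Poincar\'e inequality in $L^4$ gives $R(Y,v)=\muu_N(R)+O_4(\delta)$. The difference $R(Y+\Theta,v)-R(Y,v)$ equals $\int_0^1\jb{\nabla_uR(Y+r\Theta,v),\Theta}dr$, and $\|\Theta\|_{H^{7/8}}=O(1)$.
\end{proof}

\begin{lemma}\label{L:J}
Let $J_{M,t}=\jb{\Psi(u),\nabla_u[P_M(z_t)]}$. Under $\rhoo_N$, we have $J_{M,t}=\gamma_M(t)+O_4(L^{-1/8})$ for a deterministic function $\gamma_M$. Moreover, $\gamma_L=0$ and
\begin{equation}\label{osc}
\frac1\tau\int_0^\tau|\gamma_{L'}(t)|\,dt\les L^{-1/20}\log2L .
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{align*}
\nabla_uJ_{M,t}&=\tfrac13\nabla^2Q(u)\,\Ld^{-1}\mathsf c_t\nabla P_M(z_t)+\mathsf c_t\nabla^2P_M(z_t)\,\mathsf c_t\Psi,\\
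\nabla_vJ_{M,t}&=\mathsf s_t\nabla^2P_M(z_t)\,\mathsf c_t\Psi .
\end{align*}
By Lemma \ref{L:adm}, Lemma \ref{L:conc} applies with $\delta=L^{-1/8}$ and $\gamma_M(t)=\muu_N(J_{M,t})$.

Since $Q$ lies in the third Wiener chaos,
\begin{equation}\label{divQ}
\jb{\Ld u,\Psi}-\operatorname{div}\Psi=Q .
\end{equation}
Thus $\gamma_M(t)=\muu_N(Q(u)P_M(z_t))$. Let $G_M(t,x)=\sum_{|n|_\infty\le M}\jb n^{-2}\cos(t\jb n)e^{in\cdot x}$. Wick's theorem gives $\gamma_L=0$ and $\gamma_{L'}=\frac23\int(G_{L'}^3-G_L^3)\,dx$. Since $\|G_{L'}-G_L\|_{L^2_x}\les L^{-1/2}$,
\[
|\gamma_{L'}(t)|\les L^{-1/2}\big(\|G_L(t)\|_{L^4_x}^2+\|G_{L'}(t)\|_{L^4_x}^2\big).
\]
By \eqref{Str}, $\|G_M\|_{L^4_{t,x}}^2\les\log2M$. The Cauchy--Schwarz inequality in $t$ bounds the left side of \eqref{osc} by $C(L\tau)^{-1/2}\log2L$.
\end{proof}

\subsection{Comparison with the linear flow}

For the rest of this section, $X(t)=(u(t),v(t))$ is the stationary solution to \eqref{SDE}.

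\begin{lemma}\label{L:lin}
For $M\in\{L,L'\}$ and $0\le s\le\tau$, there is a deterministic number $a_M(s)$ such that
\[
P_M(u(s))=P_M(z_s(X(0)))+a_M(s)+O_2(L^{-1/10}).
\]
\end{lemma}

\begin{proof}
Let $R_t=P_M\circ z_t$ and $w_t=\nabla_vR_t=\mathsf s_t\nabla P_M(z_t)$. Put $I_t=\jb{w_t,\nabla P_N(u)}$. Apply It\^o's formula to $t\mapsto R_{s-t}(X(t))$. The linear Hamiltonian terms cancel, and
\begin{align*}
P_M(u(s))-R_s(X(0))={}&\int_0^s\big[\s I_{s-t}-2\phi'(W)\jb{u,w_{s-t}}+\mathcal SR_{s-t}\big](X(t))\,dt\\
&+\sqrt2\int_0^s\jb{w_{s-t}(X(t)),d\beta(t)} .
\end{align*}

Set $\tilde w_t=\mathsf s_t\pi_M\nabla P_N(u)$. Both $w_t$ and $\tilde w_t$ have frequencies $\les L$. So \eqref{a1} with $\eps=\frac1{20}$ gives
\[
\|w_t\|_{L^2}=O(L^{1/20}),\qquad \|w_t\|_{H^{3/4}}+\|\tilde w_t\|_{H^{3/4}}=O(L^{4/5}).
\]
Hence the martingale is $O_2(\tau^{1/2}L^{1/20})$, and $\phi'(W)\jb{u,w_t}=O(L^{4/5})$. Since $R_t$ is cubic in $v$, the norm of $\mathcal SR_t$ in $L^2(\rhoo_N)$ is at most $\sqrt3$ times that of $\|w_t\|_{L^2}$.

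Finally,
\[
\nabla_uI_t=\nabla^2P_N(u)w_t+\mathsf c_t\nabla^2P_M(z_t)\tilde w_t,\qquad
\nabla_vI_t=\mathsf s_t\nabla^2P_M(z_t)\tilde w_t .
\]
By \eqref{a1} and Lemma \ref{L:conc}, $I_t=\muu_N(I_t)+O_4(L^{4/5})$. Take $a_M(s)=\s\int_0^s\muu_N(I_t)\,dt$. By stationarity, the total error is $O_2(\tau L^{4/5}+\tau^{1/2}L^{1/20})=O_2(L^{-1/10})$.
\end{proof}

\subsection{Proof of Proposition \ref{P:avg}}

We write $\kappa=C_0\s^2$, where $C_0$ increases finitely many times. Let
\[
D_M=\frac{e^{-\s P_M}}{\rho_N(e^{-\s P_M})} .
\]
Then $D_N\rhoo_N$ is the normalization of $e^{-\phi(W)}\muu_N$, a measure of mass at most one. By Lemma \ref{L:mom}\,(ii), $\|D_1\|_{L^2(\rho_N)}\les1$. Summing over dyadic $L$, it therefore suffices to prove
\begin{equation}\label{goal}
\Big|\int_0^1\rhoo_N\big((D_{L'}-D_L)\,\TT^N_tG\big)\,dt\Big|\les L^{-1/400}\|G\|_{L^2(\rhoo_N)} .
\end{equation}

For $r\in[0,1]$, set
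\[
P=P_L+rQ,\qquad D=\frac{e^{-\s P}}{\rho_N(e^{-\s P})},\qquad m=\rho_N(DQ),\qquad q=\s(Q-m).
\]
Then $D_{L'}-D_L=\int_0^1F\,dr$ with $F=\partial_rD=-Dq$. We fix $r$. Lemma \ref{L:mom}\,(ii), convexity, and the bound $\rho_N(e^{-\s P})\rho_N(e^{\s P})\ge1$ give
\begin{equation}\label{Dq}
\|D\|_{L^8(\rho_N)}+\|q\|_{L^8(\rho_N)}\les L^\kappa .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 1: reduction to a correlation.} For $t\le\tau$, we have $\rhoo_N(F\,\TT^N_tG)=\E[F(X(\tau-t))G(X(\tau))]$. By the Cauchy--Schwarz inequality and stationarity,
\[
\Big|\frac1\tau\int_0^\tau\rhoo_N(F\,\TT^N_tG)\,dt\Big|^2\le\|G\|_{L^2(\rhoo_N)}^2\,\frac2\tau\int_0^\tau\big|\E[F(X(0))F(X(s))]\big|\,ds .
\]
Apply this to $\TT^N_{j\tau}G$ for $0\le j<1/\tau$, and average over $j$. Then \eqref{goal} follows once we show
\begin{equation}\label{corr}
\frac1\tau\int_0^\tau\big|\E[F(X(0))F(X(s))]\big|\,ds\les L^{-1/200}.
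\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: the first factor is almost a divergence.} By \eqref{divQ} and \eqref{gradV},
\[
\nabla^*(D\Psi)=D\big[Q-\s J_{N,0}+2\phi'(W)\jb{u,\Psi}+\s(1-r)J_{L,0}+\s rJ_{L',0}\big].
\]
By Lemmas \ref{L:adm} and \ref{L:J}, the bracket equals $Q-m'+O_4(L^{-1/8})$ for some constant $m'$. The left side has mean zero, so $|m-m'|\les L^{\kappa-1/8}$ by \eqref{Dq}. Therefore
\begin{equation}\label{div}
F=-\s\nabla^*(D\Psi)+O_2(L^{\kappa-1/8}).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3: the second factor is almost a function of the linear flow.} Let $\lambda=L^{1/100}$ and
\[
\tilde F=-\min(D,\lambda)\max(-\lambda,\min(q,\lambda)).
\]
Then $|F-\tilde F|\le\lambda^{-1}D|q|(D+|q|)$, which is $O_2(L^{\kappa-1/100})$ by \eqref{Dq}. Moreover, $\tilde F=\Phi(P_L,P_{L'})$ for a function $\Phi$ on $\R^2$ with $\|\Phi\|_\infty+\Lip\Phi\les L^{1/50}$. Define
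\[
\Phi_s(u,v)=\Phi\big(P_L(z_s)+a_L(s),\,P_{L'}(z_s)+a_{L'}(s)\big).
\]
By Lemma \ref{L:lin}, for $s\le\tau$,
\begin{equation}\label{second}
F(X(s))=\Phi_s(X(0))+O_2\big(L^{\kappa-1/100}+L^{1/50-1/10}\big).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 4: integration by parts.} Use \eqref{second} and then \eqref{div}. This gives
\[
\big|\E[F(X(0))F(X(s))]\big|\les L^{\kappa-1/100}+\big|\rhoo_N\big(D\jb{\Psi,\nabla_u\Phi_s}\big)\big| .
\]
By the chain rule, $|\jb{\Psi,\nabla_u\Phi_s}|\les L^{1/50}(|J_{L,s}|+|J_{L',s}|)$. By Lemma \ref{L:J}, the last term is therefore at most
\[
CL^{\kappa+1/50}\big(|\gamma_{L'}(s)|+L^{-1/8}\big).
\]
Average over $s$ and use \eqref{osc}. This proves \eqref{corr} when $\s_*$ is so small that $\kappa\le\frac1{200}$. \qed

\section{Global dynamics from the free field}\label{S:GWP}

\subsection{Global well-posedness}

In \cite[Section 6]{OOT}, equation \eqref{NLWN} is rewritten as a paracontrolled system. We call its unknown $\mathbf Z_N$. The system is driven by an enhanced data set $\Xi_N=\Xi_N(x,\xi)$. On $[0,T]$, we measure $\mathbf Z_N$ and $\Xi_N$ in the spaces $Z^{s_1,s_2,s_3}(T)$ and $\mathcal X^\eps_T$ used there.

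Let $\mathcal D(t)=e^{-t/2}(\frac34-\Delta)^{-1/2}\sin(t\sqrt{\frac34-\Delta})$, and set
\[
\mathfrak m_N(t)=1+2\big|\phi'(W_N(u^N(t)))\big|+\Big\|\int_0^t\mathcal D(t-t')\nabla V(\pi_Nu^N(t'))\,dt'\Big\|_{W^{-\eps,\infty}} .
\]
This is the function called $L(t)$ in the proof of \cite[Proposition 6.9]{OOT}. We need only the following three facts about the system.

\begin{lemma}[\cite{OOT}]\label{L:det}
Let $T\ge1$, and let $\eps>0$ be small.
\begin{itemize}
\item[(a)] For $\muu$-almost every $x$, the sequence $\Xi_N$ converges almost surely in $\mathcal X^\eps_T$.
\item[(b)] If $\|\Xi_N\|\le K$ and $\|\mathfrak m_N\|_{L^3([0,T])}\le K$, then $\|\mathbf Z_N\|\le C(T,K)$, independently of $N$.
\item[(c)] If $\Xi_N$ converges and $\liminf_N\|\mathbf Z_N\|<\infty$, then the limiting system has a solution on $[0,T]$. In that case, the whole sequence $X^N$ converges in $C([0,T];\HH^{-\frac12-\eps_0})$.
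\end{itemize}
\end{lemma}

Part (a) consists of Lemmas 5.4 and 5.6--5.10 and Remark 6.1\,(ii) of \cite{OOT}. Part (b) is the pathwise Gronwall argument in the proof of Proposition 6.9 there. The additional sum over time subintervals in that argument is bounded in terms of $T$ and $K$ by H\"older's inequality. Part (c) follows by applying the two halves of Proposition 6.8 there in turn. Parts (b) and (c) are deterministic.

\begin{proof}[Proof of Theorem \ref{T:free}\,\textup{(i)}]
We first check a static bound, which is also used in \cite{OOT}: for every finite $p$,
\begin{equation}\label{stat}
\sup_N\sup_{r\ge0}\int\|\mathcal D(r)\nabla V\|_{W^{-\eps,\infty}}^p\,d\rho_N<\infty .
\end{equation}
By Sobolev embedding and translation invariance of $\rho_N$, it suffices to show that $\jb{\nabla V,k}=O(1)$ for deterministic $k\in E_N$ with $|\widehat k(n)|\les\jb n^{-1-\eps/2}$.

Write $u=Y+\Theta$ as in Lemma \ref{L:mom}\,(i). The variance of $\jb{\wick{Y^2},k}$ is $\les\sum_n\jb n^{-3-\eps}$. The $n$th Fourier coefficient of $Yk$ has variance $\les\jb n^{-1-\eps}$. Thus $\|Yk\|_{H^{-1+\eps/4}}=O(1)$, and so $\jb{Y\Theta,k}=O(1)$. Also,
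\[
|\jb{\Theta^2,k}|\les\|\Theta\|_{H^{1-\eps/8}}^2\|k\|_{H^{-1/2+\eps/4}}=O(1).
\]
Finally, $\phi'(W_N)\jb{Y+\Theta,k}=O(1)$. This proves \eqref{stat}.

By H\"older's inequality, $\|\mathfrak m_N\|_{L^3([0,T])}^3\le C_T\int_0^TG_N(\pi_Nu^N(t))\,dt$, where
\[
G_N(u)=1+|\phi'(W_N(u))|^3+\int_0^T\|\mathcal D(r)\nabla V(u)\|_{W^{-\eps,\infty}}^3dr .
\]
By \eqref{a1} and \eqref{stat}, $\|G_N\|_{L^2(\rho_N)}\le C_T$. Apply Proposition \ref{P:avg} to $\TT^N_jG_N$ for the integers $0\le j\le T$. We obtain
\[
\sup_N\int\E\|\mathfrak m_N\|_{L^3([0,T])}^3\;e^{-\phi(W_N)}d\muu\le C_T .
\]

The martingale $W_N$ is bounded in $L^2(\mu)$, so it converges almost surely to the finite limit $W$. By Fatou's lemma, $\liminf_N\|\mathfrak m_N\|_{L^3([0,T])}<\infty$ almost surely, for $\muu$-almost every $x$. Lemma \ref{L:det} now gives convergence of $X^N$ on $[0,T]$. Since $T$ is arbitrary, $\muu(\Sigma)=1$. The statement about $x+h$ follows from the Cameron--Martin theorem.
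\end{proof}

\subsection{Convergence to the Gibbs measure}

\begin{proof}[Proof of Theorem \ref{T:free}\,\textup{(ii)}]
Let $G$ be bounded and continuous on $\HH^{-2}$. For $0\le s\le1$,
\[
|\TT^N_{t+s}G-\rhoo_N(G)|\le\TT^N_s\big|\TT^N_tG-\rhoo_N(G)\big| .
\]
Propositions \ref{P:avg} and \ref{P:mix} therefore give
\[
\int\!\!\int_t^{t+1}|\TT^N_sG-\rhoo_N(G)|\,ds\;e^{-\phi(W_N)}d\muu_N\le Ce^{-ct}\|G\|_{L^2(\rhoo_N)} .
\]
By part (i), $\TT^N_sG(\pi_Nx)\to\TT_sG(x)$ for $\muu$-almost every $x$. Dominated convergence and the weak convergence of $\rhoo_N$ yield
\begin{equation}\label{L1}
\int\!\!\int_t^{t+1}|\TT_sG-\rhoo(G)|\,ds\,d\muu_A\le Ce^{-ct}\|G\|_{L^2(\rhoo)} .
\end{equation}
Bounded continuous functions are dense in $L^2(\rhoo+\bar\nu_t)$, so \eqref{L1} holds for all bounded Borel $G$. Duality gives the first assertion of (ii).

Now let the initial law be $\varphi\,\muu_A$. Absolute continuity of its time averages follows from the case $\varphi=1$. For convergence in total variation, approximate $\varphi$ in $L^1(\muu_A)$ by bounded functions and use \eqref{L1}.
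\end{proof}

\begin{proof}[Proof of Theorem \ref{T:free}\,\textup{(iii)}]
Assume that $\|G\|_\infty+\Lip G\le1$, and let $g(s,x)=\TT_sG(x)-\rhoo(G)$. By \eqref{L1} and Theorem \ref{T:mix}, for both choices of $\varpi$,
\begin{equation}\label{g1}
\int\!\!\int_t^{t+1}|g(s,x)|\,ds\,d\varpi\le Ce^{-ct}.
\end{equation}

Let $[\,\cdot\,]_t$ denote the H\"older seminorm of order $\frac14$ on $[t,t+1]$. Let $b(u,v)$ be the $\HH^{-2}$-norm of the drift in \eqref{SDE}. By \eqref{a1}, $b=O(1)$ under $\rhoo_N$. The equation gives, in $\HH^{-2}$,
\[
[\pi_NX^N]_t\le\Big(\int_t^{t+1}b(\pi_NX^N(s))^2ds\Big)^{1/2}+\sqrt2\,[\beta]_t ,
\]
where $\beta$ is measured in $H^{-3}$. The expectation of the right side is bounded uniformly in $N$ and $t$. For data with law $\rhoo_N$, this follows from stationarity. For data weighted by $e^{-\phi(W_N)}\muu_N$, it follows from Proposition \ref{P:avg} applied to $\TT^N_tb^2$. By lower semicontinuity,
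\begin{equation}\label{g2}
\int[g(\cdot,x)]_t\,d\varpi\le\int\E[X(\cdot\,;x)]_t\,d\varpi\le C .
\end{equation}

For $0<h\le1$,
\[
\sup_{[t,t+1]}|g|\le h^{-1}\int_t^{t+1}|g|\,ds+h^{1/4}[g]_t .
\]
Choose $h=e^{-4ct/5}$. Then \eqref{g1} and \eqref{g2} give $\int\sup_{[t,t+1]}|g|\,d\varpi\le Ce^{-ct/5}$. Summing over unit intervals and renaming $c$ proves the stated estimate.

With this new $c$, the function $\sum_{j\ge0}e^{cj/2}\sup_{s\ge j}|g(s,x)|$ is $\varpi$-integrable, and hence finite almost everywhere. This proves the last assertion, since $\muu_A$ and $\muu$ have the same null sets.
\end{proof}

\end{document}
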